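\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\def\R{\mathbb R}
\def\fa{\mathfrak a}\def\fg{\mathfrak g}\def\fh{\mathfrak h}
\def\fk{\mathfrak k}\def\fl{\mathfrak l}\def\fm{\mathfrak m}
\def\fn{\mathfrak n}\def\fp{\mathfrak p}\def\fq{\mathfrak q}
\def\fs{\mathfrak s}\def\fc{\mathfrak c}
\def\cD{\mathcal D}\def\cF{\mathcal F}\def\cH{\mathcal H}
\def\cK{\mathcal K}\def\cP{\mathcal P}\def\cR{\mathcal R}
\def\cT{\mathcal T}\def\cZ{\mathcal Z}
\def\Ad{\operatorname{Ad}}\def\Ind{\operatorname{Ind}}
\def\supp{\operatorname{supp}}\def\Im{\operatorname{Im}}
\def\inp#1#2{\langle #1,#2\rangle}

\begin{document}
\title{The Plancherel decomposition for symmetric spaces\\
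of semisimple groups with infinite center}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The Plancherel decomposition is established for the symmetric spaces of all
connected semisimple Lie groups, with no assumption on the center. It is
derived from a Plancherel theorem for Hermitian vector bundles of finite rank
that are homogeneous under a covering of a reductive group. The proof does not
use the known theorem for groups with finite center, and gives a short new proof of
the decomposition in that case.
\end{abstract}

\tableofcontents

\section*{Introduction}

The central problem of harmonic analysis on a semisimple symmetric space $G/H$
is to decompose $L^2(G/H)$ into representations induced from the discrete
series of smaller symmetric spaces. It was solved by Delorme \cite{Del} and by
van den Ban and Schlichtkrull \cite{BSpl} for groups of Harish-Chandra's class.
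For connected semisimple $G$ this means that the center $Z$ is finite. Later
work stays in this class, as in \cite{AHNS}, or treats algebraic groups,
as in \cite{DKKS}. The hypothesis excludes the simply connected symmetric spaces
for which the center of the maximal compactly embedded subalgebra is not
contained in $\fh$. The best known example is the universal cover of anti-de Sitter
space. In this paper we remove the hypothesis.

For the group itself, the passage from Harish-Chandra's theorem \cite{HC} to
groups with infinite center was made by Herb and Wolf \cite{HW} and by Duflo
and Vergne \cite{DV}. The universal cover of ${\rm SL}(2,\R)$ had been treated
by Puk\'anszky \cite{Puk}. Line bundles over Hermitian symmetric spaces,
homogeneous under the simply connected group, were studied by Shimeno
\cite{Shi}. To our knowledge there is no earlier result for general symmetric
spaces.

The general case is not a formal consequence of the case of finite center.
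The space $L^2(G/H)$ is a direct integral over the characters $\zeta$ of
$Z/(Z\cap H)$. Finite coverings account for the characters of finite order,
and these form a null set when $Z/(Z\cap H)$ is infinite. We therefore give an
argument that applies to every $\zeta$ at once.

Its ingredients have several origins. The temperedness of the Plancherel
functionals is due to Bernstein \cite{Ber}. Constant terms go back to
Harish-Chandra, and were developed for symmetric and spherical spaces in
\cite{Car} and \cite{DKS}. The comparison of Plancherel measures by averaging
translates of a test function is also Bernstein's idea; see \cite{SV} and
\cite{DKKS}. Wave operators are constructed by Cook's method, see \cite{RS},
and scattering theory was applied to Riemannian symmetric spaces by
Semenov-Tian-Shansky \cite{STS}. In \cite{SV} and \cite{DKKS} the averaging
argument relies on estimates that are uniform in the representation. We use
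only the inequality given by Fatou's lemma and obtain the isometry from the
wave operators. As a result, no uniform estimates and no information on the
parameters of the discrete series are needed.

We now describe the results. Let $G$ be a connected semisimple Lie group,
$\sigma$ an involution of $G$, and $H_0$ an open subgroup of the group of fixed
points. Put $H=H_0Z$ and let $\widehat Z_0$ be the compact group of unitary
characters of $H/H_0\simeq Z/(Z\cap H_0)$. Let $\theta$ be a Cartan involution
commuting with $\sigma$, and $K$ its group of fixed points, which contains $Z$.
Let $\fa$ be a maximal abelian subspace on which both involutions equal $-1$.
Let $\cR$ be a set of representatives for the $\sigma\theta$-stable parabolic
subgroups containing $\exp\fa$, modulo the normalizer of $\fa$ in $K\cap H$.
Each $P\in\cR$ decomposes as $P=M_PA_PN_P$ with $\fa_P\subset\fa$, and determines
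an open chamber $\fa_P^+$ in $\fa_P\simeq\fa_P^*$. Let $L^2_d(X_P,\zeta)$ be the
discrete part of the representation of $M_P$ induced from $\zeta|_{M_P\cap H}$.
The following is Theorem \ref{t:center}.

\medbreak\noindent
{\bf The Plancherel decomposition.} {\sl There is a unitary equivalence
$$
L^2(G/H_0)\;\simeq\;\bigoplus_{P\in\cR}\ \int^\oplus_{\widehat Z_0}\int^\oplus_{\fa_P^+}
\Ind_P^G\big(L^2_d(X_P,\zeta)\otimes e^{i\lambda}\otimes 1\big)\,d\lambda\,d\zeta,
$$
where $d\zeta$ is Haar measure and $d\lambda$ is Lebesgue measure.}
\medbreak

In fact we prove a Plancherel formula for every single $\zeta$, and more
generally for every finite dimensional unitary representation $\chi$ of $H$
that is scalar on $Z$; see Theorem \ref{t:main}. The Fourier transform is given
by generalized eigenfunctions, which are characterized by their asymptotic
behavior. As in \cite{Del} and \cite{BSpl}, the discrete series are the building
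blocks of the formula. Their classification, which for finite center is the
subject of \cite{FJ} and \cite{OM}, is a separate question that we do not address.

Section \ref{s:orthant} contains preliminaries on differential equations, and
Section \ref{s:notation} fixes the notation. In Section \ref{s:walls} we define
the constant terms of a tempered $H$-equivariant functional. In Section
\ref{s:regular} we show that almost every functional in the spectral decomposition
is {\em regular}: its constant terms have no polynomial factors and no exponents
on root hyperplanes.

In Section \ref{s:outgoing} we prove that a regular functional is determined by
its outgoing part, that is, by the square integrable coefficients whose exponents
lie in the positive chambers. The coefficients are linked by Green's formula in
parabolic subgroups of relative rank one. This use of Green's formula is familiar
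from the Maass--Selberg relations \cite{HC}. The propagation of vanishing from one
coefficient to the next through rank one subgroups occurs, for holomorphic
families, in \cite[Thm.~9.10]{BSfam}.

In Section \ref{s:wave} each series is embedded isometrically by means of the
unitary group generated by the Casimir operator. The functionals occurring in
the orthogonal complement of these embeddings have no outgoing part, and hence
vanish. This gives the main theorems in Section \ref{s:main}.

\section{Constant terms on an orthant}\label{s:orthant}

Let $V$ be a finite dimensional Hilbert space. A {\em unitary exponential
polynomial} on a real linear space is a finite sum
$e(x)=\sum_\lambda q_\lambda(x)e^{-i\lambda(x)}$, where the $\lambda$ are distinct
real linear forms and the $q_\lambda$ are $V$-valued polynomials.

\begin{lemma}\label{l:mean}
Let $x$ be such that the numbers $\lambda(x)$ are distinct modulo $2\pi$, and the
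leading homogeneous part of each non-zero $q_\lambda$ is non-zero at $x$. Then,
as $N\to\infty$,
$$
\frac1N\sum_{N<n\le 2N}|e(nx)|^2
$$
tends to $\sum_\lambda|q_\lambda|^2$ if all $q_\lambda$ are constant, and to
$\infty$ otherwise.
\end{lemma}

\begin{proof}
Let $d$ be the largest degree. The diagonal terms contribute $(c+o(1))N^{2d}$,
with $c>0$ if $e\ne0$. By partial summation the other terms contribute $O(N^{2d-1})$.
\end{proof}

The admissible $x$ form an open dense set. Hence $e=0$ if $e$ tends to zero along
all rays of an open cone. The same computation with integrals shows that, in one
variable, a non-zero $e$ is not square integrable on a half line.

\begin{lemma}\label{l:ode}
Let $p$ be a monic polynomial of degree $n\geq1$, and let $d\geq0$, $\epsilon>0$.
There exist $c,\epsilon'>0$ with the following property. Let
$u\in C^\infty([0,\infty),V)$ satisfy
$$
|u^{(j)}(t)|\le M(1+t)^d\quad(j<n),\qquad |p(\partial)u(t)|\le Me^{-\epsilon t}(1+t)^d.
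$$
Then there is a unique unitary exponential polynomial $Tu$ with
$|u-Tu|\le cMe^{-\epsilon' t}$. It is annihilated by $p(\partial)$, and its
coefficients are bounded by $cM$.
\end{lemma}

\begin{proof}
The vector $U=(u,\dots,u^{(n-1)})$ satisfies $U'=\Gamma U+R$, where $\Gamma$ is
the companion matrix of $p$ and $|R|=|p(\partial)u|$. Write $U=U_-+U_0+U_+$
according to the sign of the real parts of the eigenvalues of $\Gamma$, and
decompose $R$ likewise. Then
\begin{align}
U_-(t)&=e^{t\Gamma}U_-(0)+\int_0^te^{(t-s)\Gamma}R_-(s)\,ds,\qquad
U_+(t)=-\int_t^\infty e^{(t-s)\Gamma}R_+(s)\,ds,\nonumber\\
U_0(t)&=e^{t\Gamma}\Big(U_0(0)+\int_0^\infty e^{-s\Gamma}R_0(s)\,ds\Big)
-\int_t^\infty e^{(t-s)\Gamma}R_0(s)\,ds.\label{e:U0}
\end{align}
The formula for $U_+$ uses the polynomial growth of $U$. Let $Tu$ be the first
component of the first term in (\ref{e:U0}). All other terms decay exponentially.
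\end{proof}

\begin{defi}\label{d:T}
Fix non-constant monic polynomials $p_1,\dots,p_r$. By $\cT$ we denote the space
of smooth functions $f:[0,\infty)^r\to V$ for which there are $d$ and $\epsilon>0$
such that, for every multi-index $\beta$ and every $i$,
$$
\partial^\beta f=O\big((1+|t|)^d\big),\qquad
p_i(\partial_i)\partial^\beta f=O\big(e^{-\epsilon t_i}(1+|t|)^d\big).
$$
\end{defi}

Below, the values of $d$ and $\epsilon$ may change from line to line. Let $T_i$
be the operator of Lemma \ref{l:ode} in the variable $t_i$.

\begin{prop}\label{p:T}
The $T_i$ are commuting projections of $\cT$, and commute with differentiation.
For $I\subset\{1,\dots,r\}$ put $T_I=\prod_{i\in I}T_i$. Let $f\in\cT$ and $I\ne\emptyset$.
\begin{enumerate}
\item[{\rm(a)}] $T_If$ is a unitary exponential polynomial in $(t_i)_{i\in I}$,
annihilated by $p_i(\partial_i)$ for $i\in I$. Its coefficients are functions of
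class $\cT$ in the other variables.
\item[{\rm(b)}] $f-T_If=O\big(e^{-\epsilon\min_{i\in I}t_i}(1+|t|)^d\big)$.
\item[{\rm(c)}] If $T_if=0$ for all $i\in I$, then
$f=O\big(e^{-\epsilon\max_{i\in I}t_i}(1+|t|)^d\big)$.
\end{enumerate}
Each implied constant is bounded linearly in terms of finitely many of the
constants of Definition \ref{d:T}.
\end{prop}

\begin{proof}
By (\ref{e:U0}), $T_if$ is smooth and $T_i$ commutes with $\partial_j$ for
$j\neq i$. By uniqueness it also commutes with $\partial_i$, and $T_i^2=T_i$.
Lemma \ref{l:ode} gives the polynomial bounds for $T_if$, and (b) for $I=\{i\}$.

For $j\ne i$, the geometric mean of two estimates gives
$$
p_i(\partial_i)p_j(\partial_j)\partial^\beta f=O\big(e^{-\epsilon(t_i+t_j)/2}(1+|t|)^d\big).
$$
Hence Lemma \ref{l:ode} applies to $p_j(\partial_j)\partial^\beta f$ with a constant
$M$ that decays exponentially in $t_j$. Thus $T_if\in\cT$. The coefficients of
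$T_if$ are linear combinations of its derivatives at $t_i=0$, so they are of class
$\cT$. Now (a) follows by iteration and (b) by telescoping, for any order of the
factors. Together they characterize $T_If$, so the $T_i$ commute. Finally, (c)
follows from (b) applied to each $\{i\}$.
\end{proof}

By (a), $T_If$ extends with polynomial growth to all real values of the $t_i$, $i\in I$.

\section{Notation, boundary degenerations}\label{s:notation}

Let $\bar G$ be a real reductive group of Harish-Chandra's class, $\sigma$ an
involution, and $\bar H$ an open subgroup of $\bar G^\sigma$. Let $\theta$ be a
Cartan involution commuting with $\sigma$, and $\bar K=\bar G^\theta$. The structure
theory recalled below can be found in \cite{Ban}.

Let $G\to\bar G$ be a surjective homomorphism of second countable Lie groups
whose kernel $Z$ is discrete and central. Let $H$ and $K$ be the full preimages
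of $\bar H$ and $\bar K$, and put $X=G/H=\bar G/\bar H$. We fix a finite dimensional
unitary representation $(\chi,V)$ of $H$ in which $Z$ acts by a character $\zeta$.
A {\em section on $X$} is a function $F:G\to V$ with $F(gh)=\chi(h)^{-1}F(g)$.
The square integrable sections form a unitary representation $L^2(X,\chi)$ of $G$,
in which $Z$ acts by $\zeta$. The closed span of its irreducible subrepresentations
is denoted by $L^2_d(X,\chi)$. Inner products are linear in the first variable.

Write $\fg=\fk\oplus\fp=\fh\oplus\fq$ for the eigenspace decompositions, and put
$\fs=\fp\cap\fq$. We assume that $\fs$ meets the center of $\fg$ trivially. Fix a
symmetric bilinear form $B$ on $\fg$, invariant under $G$, $\sigma$ and $\theta$,
such that $-B(\,\cdot\,,\theta\,\cdot\,)$ is positive definite. Let $C$ be its
Casimir element, and $\cZ(\fg)$ the center of $U(\fg)$.

Let $\fa\subset\fs$ be maximal abelian. We identify $\fa$ with its dual by $B$.
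Let $\Sigma$ be the root system of $\fa$ in $\fg$, let $\fg_\alpha^\pm$ be the
eigenspaces of $\sigma\theta$ in $\fg_\alpha$, and put
$m_\alpha^\pm=\dim\fg_\alpha^\pm$. Let $W_H$ be the image of $N_{K\cap H}(\fa)$ in
the Weyl group. Then $G=K\exp(\fa)H$, where the component in $\fa$ is unique up to
$W_H$. We normalize the invariant measure by
\begin{equation}\label{e:measure}
\int_XF=\frac1{|W_H|}\int_{K/Z}\int_\fa F(k\exp x)J(x)\,dx\,dk,\quad
J=\prod_{\alpha>0}|e^\alpha-e^{-\alpha}|^{m_\alpha^+}(e^\alpha+e^{-\alpha})^{m_\alpha^-},
\end{equation}
where $dk$ has mass one. Put $\rho(x)=\frac12\sum_{\alpha>0}\dim\fg_\alpha\,|\alpha(x)|$.
Then $J=O(e^{2\rho})$.

Let $\cP$ be the set of preimages in $G$ of the $\sigma\theta$-stable parabolic
subgroups of $\bar G$ containing $\exp\fa$. They correspond to the facets of $\Sigma$.
For $P\in\cP$ let $\fa_P^+$ be the facet, $\fa_P$ its span, and $\fa^P$ the
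orthogonal complement of $\fa_P$ in $\fa$. Let $\Sigma(P)$ be the set of roots
positive on $\fa_P^+$, let $\fn_P$ be the sum of their root spaces, and let $\rho_P\in\fa_P$
be half their sum, counted with multiplicities. Then $P=L_PN_P$ with $N_P=\exp\fn_P$.
The centralizer $L_P$ of $\fa_P$ splits as $M_P\times A_P$, with $A_P=\exp\fa_P$
and $L_P\cap H\subset M_P$. Note that $\fa_G^+=\{0\}$.

The data $M_P$, $M_P\cap H$, $\chi$ satisfy the assumptions made above, with
$\fa^P$ in place of $\fa$. We put
$$
X_P=M_P/(M_P\cap H),\qquad Y_P=G/(M_P\cap H)N_P,
$$
and write $J^P$ for the analogue of $J$ for $X_P$. Sections on $Y_P$ are defined
by means of $\chi\otimes1$. The invariant measure of $Y_P$ is
$a^{2\rho_P}dk\,dm\,da$ on $K/Z\times X_P\times A_P$. Equivalently, it is given by
(\ref{e:measure}) with $J$ replaced by $J_P=e^{2\rho_P}J^P$, and $W_H$ by the
stabilizer of $P$ in $W_H$.

The spaces $X$ and $Y_P$ can be identified over the open cone
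$$
S_P=\{x\in\fa\mid\alpha(x)>0\ \text{ for all }\alpha\in\Sigma(P)\}.
$$

\begin{lemma}\label{l:sharp}
Let $f$ be a smooth section on $Y_P$ with compact support in the image of
$K\exp S_P$. There is a unique smooth section $f^\sharp$ on $X$, supported in the
image of $K\exp S_P$, that agrees with $f$ on $K\exp S_P$. Under this
identification the ratio of the invariant measures is
\begin{equation}\label{e:ratio}
J/J_P=\prod_{\alpha\in\Sigma(P)}(1-e^{-2\alpha})^{m_\alpha^+}(1+e^{-2\alpha})^{m_\alpha^-}.
\end{equation}
\end{lemma}

\begin{proof}
Put $K'=K\cap H$, $K'_P=K'\cap M_P$ and $\fs_P=\fs\cap\fl_P$. The map
$(k,x)\mapsto k\exp x$ gives diffeomorphisms $K\times_{K'}\fs\simeq X$ and
$K\times_{K'_P}\fs_P\simeq Y_P$. Hence it suffices to show that
$K'\times_{K'_P}\Ad(K'_P)S_P\to\fs$ is an open embedding.

Its differential is bijective at $x\in S_P$, because
$[x,E+\theta E]=\alpha(x)(E-\theta E)$ for $E\in\fg_\alpha^+$, $\alpha\in\Sigma(P)$.
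For injectivity, let $l\in K'$ and $x,\Ad(l)x\in S_P$. The parabolic subgroup
defined by $\Ad(l)x$ is contained in both $P$ and $lPl^{-1}$. These conjugate
groups are therefore equal, and $l\in P\cap K'=K'_P$. Formula (\ref{e:ratio})
follows from (\ref{e:measure}).
\end{proof}

Since $K/Z$ is compact, a unitary representation of $G$ in which $Z$ acts by
$\zeta$ decomposes into finite dimensional $K$-types. The isotypic projections are
integrals over $K/Z$, and the $K$-finite vectors are dense in the space of smooth vectors.

\begin{lemma}\label{l:adm}
In such a representation let $v$ be a smooth vector that is $K$-finite and
$\cZ(\fg)$-finite. Then the closed span of $Gv$ has finite $K$-multiplicities,
and is a direct sum of irreducible representations.
\end{lemma}

\begin{proof}
The $(\fg,K)$-module generated by $v$ has finite multiplicities, by
Harish-Chandra's theorem \cite[\S3.4]{Wal}. The proof of that theorem only
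uses the invariants in $S(\fp)\otimes{\rm Hom}(\tau,\tau')$ for $K$-types $\tau,\tau'$,
and $K$ acts on this space through $\bar K$. The vectors of the module are
finite under Nelson's Laplacian $C-2C_\fk$, hence analytic \cite{Nel}. Its closure is
therefore $G$-invariant. A unitary representation with finite multiplicities is
discretely decomposable.
\end{proof}

For each $P$ we fix a decomposition $L^2_d(X_P,\chi)=\bigoplus_{\xi\in\Xi_P}\cH_\xi$
into irreducible subspaces; equivalent summands have different labels. For
$\lambda\in\fa_P$ we realize
$$
I(P,\xi,\lambda)=\Ind_P^G(\xi\otimes e^{i\lambda}\otimes1)
$$
as the space of sections $\psi$ on $Y_P$ with $\psi(ga)=a^{-\rho_P-i\lambda}\psi(g)$
for $a\in A_P$, and with $m\mapsto\psi(km)$ in $\cH_\xi$. The inner product is
\begin{equation}\label{e:pairP}
(\psi,\varphi)_P=\int_{K/Z}\int_{X_P}\inp{\psi(km)}{\varphi(km)}\,dm\,dk.
\end{equation}
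Restriction to $KM_P$ identifies these Hilbert spaces for all $\lambda$. Their
common space of $K$-finite vectors is denoted by $I(P,\xi)_K$. It has finite
multiplicities by Lemma \ref{l:adm}.

\section{Tempered functionals along the walls}\label{s:walls}

In this section $\pi$ is a unitary representation of $G$ in which $Z$ acts by
$\zeta$ and $\cZ(\fg)$ acts by a character. The eigenvalue $c(\pi)$ of $C$ is real.

\begin{defi}
A {\em tempered functional} on $\pi$ is a linear map $\eta:\pi^\infty\to V$ with
$\eta\circ\pi(h)=\chi(h)\circ\eta$ for $h\in H$, such that the sections
$\varphi_v(g)=\eta(\pi(g)^{-1}v)$ satisfy
$$
|\varphi_v(k\exp x)|\le q(v)(1+|x|)^de^{-\rho(x)}\qquad(k\in K,\ x\in\fa)
$$
for some $d$ and some continuous seminorm $q$ on $\pi^\infty$.
\end{defi}

Let $\eta$ be tempered, and let $\fc\subset\fa$ be a closed Weyl chamber with simple
roots $\alpha_1,\dots,\alpha_r$. We use the coordinates $t_i=\alpha_i(x)$, and denote
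the dual basis by $\omega_1,\dots,\omega_r$. Let $\rho_\fc$ be the linear form that
equals $\rho$ on $\fc$, and put
$$
f_v(x)=e^{\rho_\fc(x)}\varphi_v(\exp x).
$$

\begin{lemma}
There are polynomials $p_i$, independent of $v$, such that $f_v|_\fc\in\cT$. The
constants in Definition \ref{d:T} are bounded by continuous seminorms of $v$.
\end{lemma}

\begin{proof}
We have $\partial_if_v=f_{v'}$ with $v'=(\rho_\fc(\omega_i)-\omega_i)v$. This gives
the polynomial bounds. For $E\in\fg_\alpha$ we have $\sigma E\in\fg_{-\alpha}$ and
$E=(E+\sigma E)-\sigma E$, whence
\begin{equation}\label{e:gain}
f_{Ev}=e^{-\alpha}\chi(E+\sigma E)f_v-e^{-2\alpha}f_{(\sigma E)v}.
\end{equation}
For any $P\in\cP$, Harish-Chandra's homomorphism $\gamma_P:\cZ(\fg)\to\cZ(\fl_P)$
satisfies $z-\gamma_P(z)\in\fn_PU(\fg)$, and $\cZ(\fl_P)$ is a finite module over its
image. Take $P$ with $\fa_P^+=\R_{>0}\,\omega_i$. Then $\omega_i\in\cZ(\fl_P)$, so a
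monic polynomial in $\omega_i$ with coefficients in $\cZ(\fg)$ lies in $\fn_PU(\fg)$.
Hence, for a suitable $p_i$, the function $p_i(\partial_i)f_v$ is a finite sum of
functions $f_{Euv}$ with $u\in U(\fg)$, $E\in\fg_\alpha$ and $\alpha\in\Sigma(P)$.
As $\alpha\ge t_i$ on $\fc$, the required estimate follows from (\ref{e:gain}).
\end{proof}

If $\fa_P^+\subset\fc$, we write $I(P)$ for the set of $i$ with $\omega_i\in\fa_P$.

\begin{prop}\label{p:ct}
For each $P\in\cP$ there is a unique continuous linear map $\eta_P:\pi^\infty\to V$
such that $\varphi_{v,P}(g)=\eta_P(\pi(g)^{-1}v)$ has the following property. The
function $e^{\rho_P(y)}\varphi_{v,P}(\exp y)$ is a unitary exponential polynomial on
$\fa_P$, and its difference with $e^{\rho_P(y)}\varphi_v(\exp y)$ tends to zero along
the rays of $\fa_P^+$.

Each $\varphi_{v,P}$ is a section on $Y_P$. If $\fa_P^+\subset\fc$, then
\begin{equation}\label{e:ct}
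T_{I(P)}f_v(x)=e^{\rho_\fc(x)}\varphi_{v,P}(\exp x)\qquad(x\in\fc+\fa_P).
\end{equation}
\end{prop}

\begin{proof}
Uniqueness follows from Lemma \ref{l:mean}. Choose $\fc\supset\fa_P^+$ and put
$\eta_P(v)=T_{I(P)}f_v(0)$. Replacing $v$ by $\pi(\exp x)^{-1}v$ replaces $f_v$ by
$e^{-\rho_\fc(x)}f_v(x+\,\cdot\,)$. By Proposition \ref{p:T} (a), (b) and Lemma
\ref{l:mean}, this gives (\ref{e:ct}) and the stated property. By uniqueness, $\eta_P$
is independent of $\fc$, and is equivariant under $M_P\cap H$, which centralizes
$\fa_P$. By (\ref{e:gain}) it vanishes on $\fn_P\pi^\infty$, so it is $N_P$-invariant.
\end{proof}

Every $x\in\fa$ lies in $\fc+\fa_P$ for some $\fc\supset\fa_P^+$. Therefore
$|\varphi_{v,P}(k\exp x)|^2J_P(x)$ has polynomial growth, uniformly in $k$.
Separating the exponents, we obtain finite sums
$$
\eta_P=\sum_{\lambda\in\fa_P}\eta_{P,\lambda},\qquad
\varphi_{v,P}=\sum_{\lambda\in\fa_P}\varphi_{v,P,\lambda},
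$$
where $a^{\rho_P+i\lambda}\varphi_{v,P,\lambda}(ga)$ is polynomial in $\log a\in\fa_P$.
Note that $\eta_G=\eta$. For $n\in N_{K\cap H}(\fa)$, uniqueness gives
\begin{equation}\label{e:conj}
\eta_{nPn^{-1},\,n\lambda}=\chi(n)\circ\eta_{P,\lambda}\circ\pi(n)^{-1}.
\end{equation}

In the following, $\inp f\varphi$ denotes the integral of the pointwise inner
product of two sections, on $X$ or on $Y_P$.

\begin{cor}\label{c:approx}
Let $D\subset S_P$ be compact. For large $t$, let $f_t$ be a smooth section on $Y_P$
supported in the image of $K\exp(tD)$, with $\|f_t\|$ bounded. Then, as $t\to\infty$,
$$
\|f_t^\sharp\|-\|f_t\|\to0,\qquad
\inp{f_t^\sharp}{\varphi_v}-\inp{f_t}{\varphi_{v,P}}\to0.
$$
\end{cor}

\begin{proof}
The cone $S_P$ is covered by the chambers containing $\fa_P^+$. By (\ref{e:ratio}),
(\ref{e:ct}) and Proposition \ref{p:T} (b), both $J/J_P-1$ and
$|\varphi_v-\varphi_{v,P}|J_P^{1/2}$ are $O(e^{-\epsilon t})$ on $K\exp(tD)$. The
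Lebesgue measure of $tD$ grows polynomially. Now apply the Cauchy--Schwarz inequality.
\end{proof}

\begin{lemma}\label{l:decay}
Let $v$ be a smooth vector of an irreducible subrepresentation of $L^2(X,\chi)$.
Then $v(k\exp x)=O(e^{-\rho(x)-\epsilon|x|})$ for some $\epsilon>0$.
\end{lemma}

\begin{proof}
Evaluation at $e$ is a tempered functional, by the Sobolev inequality
(\ref{e:sobolev}) with $s=0$, and $\varphi_v=v$. On a half line
$x_0+\R_{\ge0}\,\omega_i$ with $x_0$ interior to $\fc$, the function $Je^{-2\rho_\fc}$ is
bounded from below. By (\ref{e:measure}), $f_{\pi(k)^{-1}v}$ is square integrable on
this half line for almost all $(k,x_0)$. Then $T_if_{\pi(k)^{-1}v}$ vanishes on it.
By continuity $T_if_{\pi(k)^{-1}v}=0$ for all $k$ and $i$. Apply Proposition \ref{p:T} (c).
\end{proof}

We apply this lemma to $M_P$. It shows that, for $\psi\in I(P,\xi)_K$, the function
$\psi(k\exp x)J^P(x)^{1/2}$ decays exponentially on $\fa^P$, and the same holds for
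the derivatives of $\psi$. In particular, the integral $(\psi,\varphi_{v,P,\lambda})_P$
of (\ref{e:pairP}) converges.

\section{Regular functionals}\label{s:regular}

\begin{defi}\label{d:reg}
A tempered functional $\eta$ is called {\em regular} if the following conditions
hold whenever $\eta_{P,\lambda}\neq0$.
\begin{enumerate}
\item[{\rm(a)}] $\varphi_{v,P,\lambda}(ga)=a^{-\rho_P-i\lambda}\varphi_{v,P,\lambda}(g)$
for all $v$, $g$ and $a\in A_P$.
\item[{\rm(b)}] $\inp\lambda\alpha\neq0$ for all $\alpha\in\Sigma(P)$.
\end{enumerate}
\end{defi}

The regular functionals on $\pi$ form a linear space.

Let $\cK\subset L^2(X,\chi)$ be a closed invariant subspace. By a {\em disintegration}
of $\cK$ we mean a direct integral decomposition $\cK\simeq\int^\oplus\pi_\omega\,d\mu(\omega)$
in which $\cZ(\fg)$ acts on each $\pi_\omega$ by a character. Any decomposition into
irreducibles has this property, because $\Ad(G)$ fixes $\cZ(\fg)$. For $F\in L^2(X,\chi)$
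we write $F_\omega$ for the components of its orthogonal projection onto $\cK$.
The following form of Bernstein's theorem \cite{Ber} is proved in the appendix.

\begin{prop}\label{p:dis}
Given a disintegration, there is for almost every $\omega$ a tempered functional
$\eta^\omega$ on $\pi_\omega$ with the following property. For each smooth compactly
supported section $F$ on $X$, we have for almost every $\omega$
$$
\inp{F_\omega}v=\inp F{\varphi^\omega_v}\qquad(v\in\pi_\omega^\infty).
$$
\end{prop}

\begin{prop}\label{p:reg}
The functional $\eta^\omega$ is regular for almost every $\omega$.
\end{prop}

\begin{proof}
Fix $P\neq G$. The space $\fa_P$ acts unitarily on sections on $Y_P$ by
$f^y(g)=e^{-\rho_P(y)}f(g\exp(-y))$. Let $f$ be smooth with compact support, and let
$y\in\fa_P^+$. Corollary \ref{c:approx} applies to the sequence $f^{ny}$. Put
$$
N_{f,y}(\omega)=\liminf_{N\to\infty}\frac1N\sum_{N<n\le2N}\|((f^{ny})^\sharp)_\omega\|^2.
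$$
By Fatou's lemma,
\begin{equation}\label{e:fatou}
\int N_{f,y}\,d\mu\le\|f\|^2.
\end{equation}
By Proposition \ref{p:dis} and Corollary \ref{c:approx}, for almost every $\omega$
and all smooth $v$,
\begin{equation}\label{e:lower}
\liminf_{N\to\infty}\frac1N\sum_{N<n\le2N}|\inp{f^{ny}}{\varphi^\omega_{v,P}}|^2
\le N_{f,y}(\omega)\|v\|^2.
\end{equation}
Let $y$ run through a countable dense subset of $\fa_P^+$. Let $f$ run through a
countable set of test sections that separates the continuous sections on $Y_P$.
Outside a single null set, (\ref{e:lower}) then holds with a finite right-hand side.
The function $y\mapsto\inp{f^y}{\varphi^\omega_{v,P}}$ is a unitary exponential
polynomial. By Lemma \ref{l:mean} its coefficients are constant. This proves (a),
and gives
\begin{equation}\label{e:coef}
\sum_\lambda|\inp f{\varphi^\omega_{v,P,\lambda}}|^2\le N_{f,y}(\omega)\|v\|^2
\end{equation}
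for every $y$ in our countable set that separates the exponents of $\eta^\omega_P$
modulo $2\pi$.

Let $\alpha\in\Sigma(P)$, and let $z\neq0$ be its orthogonal projection onto $\fa_P$.
Put $f_m=\frac1m\sum_{j=1}^mf^{jz}$. Since $f$ has compact support,
$\|f_m\|^2=O(1/m)$. By (\ref{e:fatou}), $\inf_mN_{f_m,y}(\omega)=0$ outside a further
null set, and we may assume that (\ref{e:coef}) holds for all $f_m$ as well. If
$\inp\lambda\alpha=0$, then
$\inp{f_m}{\varphi^\omega_{v,P,\lambda}}=\inp f{\varphi^\omega_{v,P,\lambda}}$ by (a).
Hence this number is zero, for all $f$ and $v$. This proves (b).
\end{proof}

\section{Functionals without outgoing part}\label{s:outgoing}

We fix a set $\cR\subset\cP$ of representatives for the $W_H$-orbits.

\begin{thm}\label{t:vanish}
Let $\eta$ be a regular functional on $\pi$. Assume that
\begin{equation}\label{e:noout}
(\psi,\varphi_{v,P,\lambda})_P=0
\end{equation}
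for all $P\in\cR$, $\lambda\in\fa_P^+$, $\xi\in\Xi_P$, $\psi\in I(P,\xi)_K$ and
$v\in\pi^\infty$. Then $\eta=0$.
\end{thm}

The proof follows two lemmas. In both, $\eta\neq0$ is regular and $n$ is the largest
dimension of a space $\fa_P$ with $\eta_P\neq0$.

\begin{lemma}\label{l:disc}
Let $\dim\fa_P=n$ and $\fa_P^+\subset\fc$. Write $x=x'+y$ with $x'\in\fa^P$ and
$y\in\fa_P$. Then $e^{\rho_\fc(x)}\varphi_{v,P,\lambda}(k\exp x)$ and its derivatives are
$O(e^{-\epsilon|x'|})$ on $\fc+\fa_P$, uniformly in $k$. If $v$ is $K$-finite, then
$m\mapsto\varphi_{v,P,\lambda}(km)$ belongs to $L^2_d(X_P,\chi)$.
\end{lemma}

\begin{proof}
By (\ref{e:ct}) and the maximality of $n$, we have $T_jT_{I(P)}f_v=0$ for all
$j\notin I(P)$ and all $v$. Hence these $T_j$ annihilate the coefficients of
$T_{I(P)}f_v$. The $t_j$, $j\notin I(P)$, are coordinates on $\fa^P$. The estimate
now follows from Proposition \ref{p:T} (c) and Definition \ref{d:reg} (a).

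Thus $m\mapsto\varphi_{v,P,\lambda}(km)$ is a smooth vector of $L^2(X_P,\chi)$.
It is $K\cap M_P$-finite if $v$ is $K$-finite. It is $\cZ(\fm_P)$-finite, because
$\eta_{P,\lambda}$ vanishes on $\fn_P\pi^\infty$ and $\cZ(\fl_P)$ is finite over
$\gamma_P(\cZ(\fg))$. Apply Lemma \ref{l:adm} to $M_P$.
\end{proof}

Let $Q\in\cP$ have $\dim\fa_Q=n-1$. For $P\subset Q$ with $\dim\fa_P=n$, let $e_P$ be
the unit vector in $\fa_P\cap\fa^Q$ on which the roots in $\Sigma(P)\setminus\Sigma(Q)$
are positive. Then $\rho_P-\rho_Q$ is a positive multiple of $e_P$.

\begin{lemma}[Conservation of flux]\label{l:flux}
For every $\nu\in\fa_Q$ and $v\in\pi^\infty$,
$$
\sum_{\substack{P\subset Q\\ \dim\fa_P=n}}\ \sum_{\lambda|_{\fa_Q}=\nu}
\inp\lambda{e_P}\int_{K/Z}\int_{\fa^P}|\varphi_{v,P,\lambda}(k\exp x')|^2J^P(x')\,dx'\,dk=0.
$$
\end{lemma}

\begin{proof}
Put $u=\varphi_{v,Q,\nu}$. On right $N_Q$-invariant functions, $C$ acts from the right
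as $C_{\fm_Q}+\Delta_{\fa_Q}+2\partial_{\rho_Q}$. By Definition \ref{d:reg} (a), each
section $u_k(m)=u(km)$ on $X_Q$ is therefore an eigensection of $C_{\fm_Q}$, with
the real eigenvalue $c(\pi)+|\nu|^2+|\rho_Q|^2$.

Up to a Hermitian term of order zero, $C_{\fm_Q}$ is the Laplacian of the canonical
unitary connection $\nabla$ for the pseudo-Riemannian metric $B$. Hence, for real
$h\in C_c^\infty(X_Q)$, integration by parts gives
$$
0=\Im\inp{C_{\fm_Q}u_k}{hu_k}=-\Im\int_{X_Q}\inp{\nabla_{{\rm grad}\,h}u_k}{u_k}.
$$
Take $h$ invariant under $K\cap M_Q$ with $h(\exp x)=h_0(|x|/R)$, where $h_0$ is
smooth, $h_0=1$ on $[0,1]$ and $h_0=0$ on $[2,\infty)$. The orbits of $K\cap M_Q$ are
orthogonal to $\exp\fa^Q$, so ${\rm grad}\,h$ is radial. Integrating over $k$ we find
\begin{equation}\label{e:green}
\int_{K/Z}\int_{\fa^Q}\frac1R\,h_0'\Big(\frac{|x|}R\Big)\,
\Im\inp{\partial_{x/|x|}u}u(k\exp x)\,J^Q(x)\,dx\,dk=0.
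\end{equation}

We compute the limit for $R\to\infty$ on one chamber $(\fc+\fa_Q)\cap\fa^Q$, where
$\fc\supset\fa_Q^+$. Put $g(x)=e^{\rho_\fc(x)}u(k\exp x)$. In (\ref{e:green}) we may
replace $u$ by $g$, and $J^Q$ by the bounded function $e^{-2\rho_\fc}J^Q$.
For distinct $i,j\notin I(Q)$ we have $T_iT_jg=0$, by the maximality of $n$. Hence
$$
g=\sum_{j\notin I(Q)}T_jg+\prod_{j\notin I(Q)}(1-T_j)\,g.
$$
The last term and its derivatives decay exponentially, by Proposition \ref{p:T} (c).
Let $P$ be given by $I(P)=I(Q)\cup\{j\}$, and write $x=se_P+x'$ with $x'\in\fa^P$.
By (\ref{e:ct}),
$$
T_jg(x)=\sum_{\lambda|_{\fa_Q}=\nu}e^{-is\inp\lambda{e_P}}\,
e^{\rho_\fc(x')}\varphi_{v,P,\lambda}(k\exp x').
$$
By Lemma \ref{l:disc} this function and its derivatives are $O(e^{-\epsilon|x'|})$.
Products of terms with different $j$ are therefore $O(e^{-\epsilon|x|})$, and do not
contribute to the limit.

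For the terms with equal $j$ we integrate first over $s$. For fixed $x'$ and
$s\to\infty$ we have $x/|x|\to e_P$ and
$e^{-2\rho_\fc(x)}J^Q(x)\to e^{-2\rho_\fc(x')}J^P(x')$. Moreover,
$$
\int_0^\infty R^{-1}h_0'(s/R)\,e^{i\tau s}\,ds
$$
equals $-1$ for $\tau=0$ and tends to $0$ for real $\tau\neq0$. So only the diagonal
terms in $\lambda$ survive. By dominated convergence in $x'$, the limit is the term
for $P$ in the lemma, with $x'$ restricted to the chamber of $\fa^P$ determined by
$\fc$. Summation over $j$ and $\fc$ gives the result.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:vanish}]
Assume $\eta\neq0$. Among the finitely many pairs $(P,\lambda)$ with $\dim\fa_P=n$
and $\eta_{P,\lambda}\neq0$, choose one for which $\inp\lambda{\rho_P}$ is maximal. By
(\ref{e:conj}) we may take $P\in\cR$. Choose a $K$-finite $v$ with
$\varphi_{v,P,\lambda}\neq0$. By Lemma \ref{l:disc} there are $\xi$ and
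$\psi\in I(P,\xi)_K$ with $(\psi,\varphi_{v,P,\lambda})_P\neq0$. Hence
$\lambda\notin\fa_P^+$ by (\ref{e:noout}), and in particular $n>0$.

Choose $\fc\supset\fa_P^+$. By Definition \ref{d:reg} (b) there is an $i\in I(P)$ with
$\inp\lambda{\alpha_i}<0$. Define $Q$ by $I(Q)=I(P)\setminus\{i\}$, and put
$\nu=\lambda|_{\fa_Q}$. The projection of $\alpha_i$ onto $\fa_P$ is a positive multiple
of $e_P$, so $\inp\lambda{e_P}<0$. The sum in Lemma \ref{l:flux} thus has a negative
term. It must also have a positive term, say for $(P',\lambda')$. Then
$\eta_{P',\lambda'}\neq0$ and
$$
\inp{\lambda'}{\rho_{P'}}>\inp\nu{\rho_Q}>\inp\lambda{\rho_P},
$$
which contradicts the choice of $(P,\lambda)$.
\end{proof}

\section{Wave operators}\label{s:wave}

Let $P\in\cR$. Let $d\lambda$ be the measure on $\fa_P$ dual to Lebesgue measure,
and the unit mass if $P=G$. Fourier transformation along $A_P$ identifies
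$$
\cH_P^+=\bigoplus_{\xi\in\Xi_P}\int_{\fa_P^+}^\oplus I(P,\xi,\lambda)\,d\lambda
$$
with a closed invariant subspace of $L^2(Y_P,\chi)$. For $\psi\in I(P,\xi)_K$ and
$b\in C_c^\infty(\fa_P^+)$, the field $\lambda\mapsto b(\lambda)\psi$ corresponds to
the section
\begin{equation}\label{e:packet}
f(km\exp y)=e^{-\rho_P(y)}\psi(km)\int b(\lambda)e^{-i\lambda(y)}\,d\lambda.
\end{equation}
Let $\cD_P$ be the span of these sections. It is dense in $\cH_P^+$. It is stable
under $U(\fg)$, since the action on $I(P,\xi)_K$ is polynomial in $\lambda$.

For $f\in\cD_P$ the function $f(k\exp x)J_P(x)^{1/2}$ decays rapidly, by Lemma
\ref{l:decay}. Hence $\inp f{\varphi_{v,P}}$ is defined for every tempered functional.
If the functional is regular and $f$ is given by (\ref{e:packet}), then
\begin{equation}\label{e:pairing}
\inp f{\varphi_{v,P}}=\sum_\lambda b(\lambda)\,(\psi,\varphi_{v,P,\lambda})_P.
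\end{equation}

We first compare the Casimir operators of $X$ and $Y_P$.

\begin{lemma}\label{l:casimir}
Let $D\subset S_P$ be compact. There are $c,\epsilon>0$ such that, for $t\ge1$ and
every smooth section $f$ on $Y_P$ supported in the image of $K\exp(tD)$,
$$
|C(f^\sharp)-(Cf)^\sharp|(k\exp x)\le c\,e^{-\epsilon t}\,|f|_*(k,x)\qquad(x\in tD).
$$
Here $|f|_*$ is the sum of the norms of the derivatives of $f(k\exp x)$ of order at
most one in $x$, and of those of order at most two in $k$.
\end{lemma}

\begin{proof}
We let $C$ act from the right. Choose an orthonormal basis of $\fn_P$ consisting of
vectors $E\in\fg_\alpha^\delta$, $\delta=\pm1$. Then $[E,\theta E]=-\alpha\in\fa$, and
$$
C=C_{\fl_P}-\sum_E(E\,\theta E+\theta E\,E).
$$
The sections $f$ and $f^\sharp$ agree on an open subset of $KL_P$ containing
$K\exp S_P$, so $C_{\fl_P}$ acts on them in the same way. Since $f$ is right
$N_P$-invariant, $-(E\,\theta E+\theta E\,E)$ acts on $f$ as $\partial_\alpha$.

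For $a=\exp x$ put
$$
U=\Ad(a^{-1})(E+\theta E),\quad U'=E+\sigma E,\quad
s=a^\alpha-\delta a^{-\alpha},\quad s'=a^\alpha+\delta a^{-\alpha}.
$$
Then $sE=a^\alpha U'-\delta U$, $s\,\theta E=U-a^{-\alpha}U'$ and $[U',U]=-s\alpha$. Hence
\begin{equation}\label{e:radial}
-(E\,\theta E+\theta E\,E)=\frac{s'}s\,\alpha+\frac2{s^2}\big(\delta U^2+U'^2-s'\,UU'\big).
\end{equation}
On $f^\sharp$ at the point $ka$, the element $U$ acts as a derivative in $k$, and
$U'$ acts as $-\chi(U')$. On $tD$ the coefficients $s'/s-1$, $s^{-2}$ and $s's^{-2}$ are
$O(e^{-\epsilon t})$.
\end{proof}

In any unitary representation, $C$ is essentially self-adjoint on the smooth vectors
\cite{NS}. For $f\in\cD_P$ put $f_t=e^{-itC}f$. If $f$ is given by (\ref{e:packet}),
then $f_t$ is obtained by replacing $b$ with $e^{-itc}e^{it|\lambda|^2}b$, where $c$ is
a real constant depending on $\xi$.

Let $D_0\subset\fa_P^+$ be a compact set containing $2\supp b$ for all terms of $f$.
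Choose $\kappa\in C_c^\infty(S_P)$ equal to $1$ near $D_0$, of the form
$\kappa(x'+y)=\kappa_1(|x'|)\kappa_2(y)$ for $x'\in\fa^P$ and $y\in\fa_P$. Its support can
be taken arbitrarily close to $D_0$. Then $\kappa_t(k\exp x)=\kappa(x/t)$ defines a
smooth function on $Y_P$.

\begin{prop}\label{p:wave}
For $f\in\cD_P$ the limit
$$
\Omega_Pf=\lim_{t\to\infty}e^{itC}(\kappa_tf_t)^\sharp
$$
exists in $L^2(X,\chi)$, and is independent of $\kappa$. The map $\Omega_P$ extends to
an isometry $\cH_P^+\to L^2(X,\chi)$. The ranges for different $P\in\cR$ are orthogonal.
\end{prop}

\begin{proof}
The phase $t|\lambda|^2-\lambda(y)$ is stationary only at $y=2t\lambda$. We integrate by
parts in $\lambda$, and use the exponential decay of $\psi$. It follows that, for
$x/t$ outside any fixed neighborhood of $D_0$, and for all $N$,
\begin{equation}\label{e:tail}
|f_t|_*(k,x)\,J_P(x)^{1/2}=O\big((t+|x|)^{-N}\big).
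\end{equation}
We have $(\partial_t+iC)f_t=0$. The commutator $[\partial_t+iC,\kappa_t]$ is a first
order operator in $x$, supported where (\ref{e:tail}) holds. Its coefficients are
bounded for $t\geq1$. Indeed, by (\ref{e:radial}) for the roots $\alpha$ of $M_P$, the
only possibly singular terms are $\coth\alpha\cdot\partial_\alpha\kappa_t$, and
$\partial_\alpha\kappa$ vanishes on $\ker\alpha$. Thus
$\|(\partial_t+iC)(\kappa_tf_t)\|=O(t^{-2})$.

The $L^2$-norm of $|\kappa_tf_t|_*$ is bounded in $t$. By Lemma \ref{l:casimir} and
(\ref{e:ratio}), the smooth compactly supported sections $F_t=(\kappa_tf_t)^\sharp$
therefore satisfy
$$
\Big\|\frac d{dt}\,e^{itC}F_t\Big\|=\|(\partial_t+iC)F_t\|=O(t^{-2}).
$$
Hence the limit exists. By (\ref{e:tail}) it is independent of $\kappa$, and so it is
linear in $f$. By (\ref{e:tail}) and Corollary \ref{c:approx}, $\|F_t\|\to\|f\|$.

For different $P\in\cR$ the sets $W_H\fa_P^+$ are disjoint. With cutoff functions of
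sufficiently small support, the corresponding sections $F_t$ have disjoint supports.
This gives the orthogonality.
\end{proof}

Note that $\Omega_G$ is the inclusion of $L^2_d(X,\chi)$.

\begin{prop}\label{p:formula}
Let a disintegration of a closed invariant subspace of $L^2(X,\chi)$ be given, and let
$f\in\cD_P$. Then, for almost every $\omega$,
\begin{equation}\label{e:formula}
\inp{(\Omega_Pf)_\omega}v=\inp f{\varphi^\omega_{v,P}}\qquad(v\in\pi_\omega^\infty).
\end{equation}
\end{prop}

\begin{proof}
Along a suitable sequence $t\to\infty$ we have
$e^{itc(\pi_\omega)}(F_t)_\omega\to(\Omega_Pf)_\omega$ for almost every $\omega$. By
Proposition \ref{p:dis}, Corollary \ref{c:approx} and (\ref{e:tail}),
$$
\inp{(F_t)_\omega}v=\inp{F_t}{\varphi_v^\omega}=\inp{f_t}{\varphi^\omega_{v,P}}+o(1).
$$
All $U(\fg)$-derivatives of $f_t$ are integrable against those of $\varphi^\omega_{v,P}$,
so we may integrate by parts. Since $C\varphi^\omega_{v,P}=c(\pi_\omega)\varphi^\omega_{v,P}$,
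we obtain
$$
\frac d{dt}\inp{f_t}{\varphi^\omega_{v,P}}=-i\,c(\pi_\omega)\inp{f_t}{\varphi^\omega_{v,P}}.
$$
Thus $e^{itc(\pi_\omega)}\inp{f_t}{\varphi^\omega_{v,P}}$ is constant in $t$, and
(\ref{e:formula}) follows.
\end{proof}

\begin{cor}\label{c:equiv}
The isometry $\Omega_P$ is $G$-equivariant.
\end{cor}

\begin{proof}
Let $g\in G$, let $f\in\cD_P$, and let $p$ be the projection onto finitely many
$K$-isotypic components. The space $pI(P,\xi)_K$ is finite dimensional, and the matrix
coefficients of $g$ in $I(P,\xi,\lambda)$ are smooth in $\lambda$. Hence $pgf\in\cD_P$.
Disintegrate all of $L^2(X,\chi)$. The map $v\mapsto\varphi^\omega_{v,P}$ is equivariant,
so (\ref{e:formula}) gives $\Omega_P(pgf)=pg\,\Omega_Pf$. Now let $p$ increase to the identity.
\end{proof}

\section{The Plancherel theorem}\label{s:main}

We keep the assumptions of Section \ref{s:notation}.

\begin{thm}[Plancherel theorem]\label{t:main}\
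\begin{enumerate}
\item[{\rm(a)}] Let $P\in\cR$ and $\xi\in\Xi_P$. For almost every $\lambda\in\fa_P^+$
there is a unique regular functional on $I(P,\xi,\lambda)$ with the following property.
For all $Q\in\cR$, $\xi'\in\Xi_Q$, $\nu\in\fa_Q^+$, $\psi\in I(Q,\xi')_K$ and all smooth $v$,
\begin{equation}\label{e:normal}
(\psi,\varphi_{v,Q,\nu})_Q=
\begin{cases}(\psi,v)_P&\text{if }(Q,\xi',\nu)=(P,\xi,\lambda),\\0&\text{otherwise.}\end{cases}
\end{equation}
We write $E(P,\xi,\lambda)v$ for the associated section $\varphi_v$ on $X$.
\item[{\rm(b)}] Let $F$ be a smooth compactly supported section on $X$. For almost every
$\lambda$, the formula
$$
(\cF F(P,\xi,\lambda),v)_P=\inp F{E(P,\xi,\lambda)v}
$$
defines a vector $\cF F(P,\xi,\lambda)\in I(P,\xi,\lambda)$, and
$$
\|F\|^2=\sum_{P\in\cR}\ \sum_{\xi\in\Xi_P}\int_{\fa_P^+}\|\cF F(P,\xi,\lambda)\|^2\,d\lambda.
$$
\item[{\rm(c)}] The map $\cF$ extends to a unitary equivalence
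$$
L^2(X,\chi)\ \simeq\ \bigoplus_{P\in\cR}\int^\oplus_{\fa_P^+}
\Ind_P^G\big(L^2_d(X_P,\chi)\otimes e^{i\lambda}\otimes1\big)\,d\lambda,
$$
whose inverse is $\bigoplus_P\Omega_P$.
\end{enumerate}
\end{thm}

\begin{proof}
For each $P$, choose a countable set of functions $b\in C_c^\infty(\fa_P^+)$ such that
every point of $\fa_P^+$ admits members that do not vanish at it and have arbitrarily
small support. Choose a basis, necessarily countable, of each $I(P,\xi)_K$. This gives
countably many sections (\ref{e:packet}). For any disintegration, Propositions
\ref{p:reg} and \ref{p:formula} and formula (\ref{e:pairing}) show that, outside a single
null set, $\eta^\omega$ is regular and
\begin{equation}\label{e:key}
\inp{(\Omega_Pf)_\omega}v=\sum_\lambda b(\lambda)\,(\psi,\varphi^\omega_{v,P,\lambda})_P
\end{equation}
for all these sections $f$. The sum is finite. By our choice of the functions $b$, the
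left-hand sides therefore determine each $(\psi,\varphi^\omega_{v,P,\lambda})_P$ with
$\lambda\in\fa_P^+$.

By Proposition \ref{p:wave} and Corollary \ref{c:equiv}, $\Omega=\bigoplus_P\Omega_P$ is an
equivariant isometry. Let $\cK$ be the orthogonal complement of its range, and disintegrate
$\cK$. Then the left-hand side of (\ref{e:key}) vanishes. Hence almost every $\eta^\omega$
satisfies (\ref{e:noout}), and is zero by Theorem \ref{t:vanish}. By Proposition
\ref{p:dis}, every smooth compactly supported section is orthogonal to $\cK$. Thus
$\cK=0$, and $\Omega$ is unitary.

Now $\Omega^{-1}$ is itself a disintegration of $L^2(X,\chi)$, with parameters
$\omega=(P,\xi,\lambda)$. For its functionals $\eta^\omega$, formula (\ref{e:key}) gives
(\ref{e:normal}). They are unique by Theorem \ref{t:vanish}. This proves (a).
Proposition \ref{p:dis} says that $\cF F=\Omega^{-1}F$, which proves (b) and (c).
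\end{proof}

\begin{cor}\label{c:pp}
The space $L^2_d(X,\chi)$ is the closed span of the eigenvectors of $C$. On its
orthogonal complement the spectrum of $C$ is absolutely continuous.
\end{cor}

\begin{proof}
On $I(P,\xi,\lambda)$ the operator $C$ acts by $c-|\lambda|^2$, with $c$ independent of $\lambda$.
\end{proof}

We return to the setting of the introduction. Let $G$ be connected and semisimple, with
arbitrary center $Z$. Let $\sigma$ be an involution of $G$, and $H_0$ an open subgroup of
$G^\sigma$. Then $\bar G=G/Z$ is of Harish-Chandra's class, and the image $\bar H$ of $H_0$
is open in $\bar G^\sigma$. The preceding results thus apply with $H=H_0Z$. Recall that
$\widehat Z_0$ is the dual of the discrete abelian group $H/H_0$.

\begin{thm}\label{t:center}
There is a unitary equivalence
$$
L^2(G/H_0)\;\simeq\;\bigoplus_{P\in\cR}\ \int^\oplus_{\widehat Z_0}\int^\oplus_{\fa_P^+}
\Ind_P^G\big(L^2_d(X_P,\zeta)\otimes e^{i\lambda}\otimes 1\big)\,d\lambda\,d\zeta.
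$$
Moreover, for $F\in C_c^\infty(G/H_0)$ put $F^\zeta(g)=\sum_{z\in H/H_0}\zeta(z)F(gz)$.
If $d\zeta$ has mass one, then
$$
\|F\|^2=\int_{\widehat Z_0}\sum_{P\in\cR}\ \sum_{\xi\in\Xi_P(\zeta)}\int_{\fa_P^+}
\|\cF F^\zeta(P,\xi,\lambda)\|^2\,d\lambda\,d\zeta.
$$
\end{thm}

\begin{proof}
By Fourier analysis on $H/H_0$, the map $F\mapsto(F^\zeta)$ extends to a unitary
equivalence $L^2(G/H_0)\simeq\int^\oplus L^2(X,\zeta)\,d\zeta$. The norm formula follows
from Theorem \ref{t:main} (b).

In the same way the spaces $L^2(X_P,\zeta)$ form a measurable field. By Corollary
\ref{c:pp} for $M_P$, the squared norm of the projection of a vector onto
$L^2_d(X_P,\zeta)$ is the total mass of the atoms of its spectral measure for the Casimir
operator. This mass is a measurable function of the measure. Hence the $L^2_d(X_P,\zeta)$
form a measurable field, and the right-hand side of the equivalence is defined. By Theorem
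\ref{t:main} (c), the two fields of representations over $\widehat Z_0$ are equivalent at
every point. Since $\widehat Z_0$ is a standard Borel space, their direct integrals are
equivalent \cite[\S8.2]{Dix}.
\end{proof}

\begin{rem}
For $G=\bar G$ and trivial $\chi$, Theorem \ref{t:main} (c) is the decomposition of
\cite{Del} and \cite{BSpl}, written with positive chambers instead of quotients by Weyl
groups. In that case those papers also give the meromorphic continuation of the
eigenfunctions in $\lambda$. Here the maps $E(P,\xi,\lambda)$ are obtained for almost every
$\lambda$, which suffices for the Plancherel formula; their continuation is not claimed.
\end{rem}

\section{Appendix: disintegration of the evaluation map}

We prove Proposition \ref{p:dis} by the method of \cite{Ber}. Define the weight $w$ on $X$
by $w(k\exp(x)H)=1+|x|$. Let $U\subset G$ be a compact symmetric neighborhood of $e$ whose
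image in $\bar G$ contains $\bar K\exp\{x\in\fa\mid|x|\le1\}\bar K$. Let $p=k\exp(x)H$. Then
${\rm vol}(Up)\ge ce^{2\rho(x)}$ by (\ref{e:measure}), and $w$ is comparable with $w(p)$ on
$U^3p$. For $\phi\ge0$ on $X$, the invariance of the measures gives
$$
{\rm vol}(Up)\int_U\phi(gp)\,dg\le\int_{Up}\int_{U^2}\phi(gp')\,dg\,dp'
\le{\rm vol}(U^2)\int_{U^3p}\phi.
$$
We combine this with Sobolev's lemma on $U$. Let $n=\dim G$, and let $u_j$ run through a
basis of the elements of order at most $2n$ in $U(\fg)$. Then, for every $s\geq0$ and every
smooth section $F$,
\begin{equation}\label{e:sobolev}
|F(k\exp x)|\le c_s\,(1+|x|)^se^{-\rho(x)}\sum_j\|w^{-s}u_jF\|.
\end{equation}

\begin{proof}[Proof of Proposition \ref{p:dis}]
Let $D=(1-\sum E_i^2)^n$, where the $E_i$ form an orthonormal basis of $\fg$. In every
unitary representation, $D$ has a bounded inverse $S$, and the operators $u_jS$ are bounded,
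uniformly in the representation \cite{Nel}. On $\cK$ the operator $S$ decomposes into
operators $S_\omega$.

By (\ref{e:sobolev}), $F\mapsto(SF)(e)$ is a bounded map $\cK\to V$. It therefore equals
$F\mapsto\int\beta_\omega(F_\omega)\,d\mu$, for a square integrable field of maps $\beta_\omega$
into $V$. Put $\eta^\omega=\beta_\omega\circ\pi_\omega(D)$. Then
$F(e)=\int\eta^\omega(F_\omega)\,d\mu$ for smooth $F\in\cK$. This formula determines the
$\eta^\omega$ almost everywhere, since $F_\omega$ may be multiplied by any bounded measurable
function of $\omega$. Using a countable dense subset of $H$, we see that almost every
$\eta^\omega$ is $H$-equivariant.

The maps $\beta_\omega(g)=\eta^\omega\pi_\omega(g)^{-1}S_\omega$ are bounded, and
\begin{equation}\label{e:kernel}
(SF)(g)=\int\beta_\omega(g)F_\omega\,d\mu(\omega)\qquad(F\in\cK).
\end{equation}
By (\ref{e:sobolev}) with $s=0$, their Hilbert--Schmidt norms satisfy
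$$
\int\|\beta_\omega(k\exp x)\|^2\,d\mu\le ce^{-2\rho(x)}.
$$
Take $s=\dim\fa$, multiply by $w^{-2s}$, and integrate over $X$. Since $J=O(e^{2\rho})$, the
result is finite. Hence $\|w^{-s}\varphi_v^\omega\|\le c_\omega\|Dv\|$ for almost every $\omega$
and all smooth $v$. By (\ref{e:sobolev}), $\eta^\omega$ is tempered.

Finally, let $F$ be a smooth section with compact support, and let $F'\in\cK$. By
(\ref{e:kernel}) and Fubini's theorem,
$$
\int\inp{F_\omega}{S_\omega F'_\omega}\,d\mu=\inp F{SF'}
=\int\!\!\int_X\inp{F(g)}{\beta_\omega(g)F'_\omega}\,d(gH)\,d\mu.
$$
Since $F'$ is arbitrary, for almost every $\omega$ the two integrands agree with an arbitrary
vector in place of $F'_\omega$. Taking this vector to be $Dv$ gives
$\inp{F_\omega}v=\inp F{\varphi_v^\omega}$.
\end{proof}

\end{document}
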